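\documentclass[reqno, 11pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\mean}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\Mean}{\mathrm E}
\newcommand{\Prob}{\mathrm P}
\newcommand{\md}{\mathrm d}
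\newcommand{\mD}{\mathrm D}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Lcov}{L^2_{\mathrm{cov}}}
\newcommand{\Lpot}{L^2_{\mathrm{pot}}}
\newcommand{\CS}{C_{\mathrm S}}

\begin{document}

\title[A short proof of the quenched CLT for ergodic conductances]
{A short proof of the invariance principle for degenerate ergodic conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We consider the variable speed random walk on $\bbZ^d$, $d\geq 2$, among
  stationary ergodic conductances, and give a short proof of the quenched
  invariance principle of Andres, Deuschel and Slowik. The proof requires only
  that the conductances and their inverses be integrable. The corrector is
  controlled at exit times, by one summation by parts of a power of the Green
  function against a stationary supersolution.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

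\subsection{The model}
Let $d\geq 2$, let $E_d$ be the set of unoriented nearest neighbor edges of
$\bbZ^d$, and write $x\sim y$ for $\{x,y\}\in E_d$. An \emph{environment} is an
element $\om$ of $\Omega:=(0,\infty)^{E_d}$, a space which carries the product
$\sigma$-field. The number $\om_{xy}=\om_{yx}:=\om(\{x,y\})$ is the
\emph{conductance} of the edge $\{x,y\}$. The lattice acts on $\Omega$ through the
shifts $(\tau_z\om)_{xy}:=\om_{x+z,y+z}$. We set
\begin{equation}\label{eq:munu}
  \mu^\om(x):=\sum_{y\sim x}\om_{xy},
  \qquad
  \nu^\om(x):=\sum_{y\sim x}\frac{1}{\om_{xy}}.
\end{equation}
The \emph{variable speed random walk} in the environment $\om$ is the continuous
time Markov chain $X=(X_t)_{t\geq0}$ with generator
\begin{equation}\label{eq:gen}
  \cL^\om f(x):=\sum_{y\sim x}\om_{xy}\big(f(y)-f(x)\big).
\end{equation}
Its law and expectation for the starting point $x$ are $\Prob_x^\om$ and
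$\Mean_x^\om$. The environment is sampled from a probability measure $\prob$ on
$\Omega$, with expectation $\mean$.

\begin{assumption}\label{ass:env}
  The measure $\prob$ is invariant under all shifts $\tau_z$, and every event
  that is invariant under all shifts has probability $0$ or $1$.
\end{assumption}

\subsection{Results}
The property to be proved is the following.

\begin{definition}
  Let $X^{(n)}_t:=n^{-1}X_{n^2t}$, and let $W$ be a standard Brownian motion in
  $\bbR^d$. The \emph{quenched functional central limit theorem} (QFCLT) holds with
  covariance matrix $\Sigma^2=\Sigma\Sigma^T$ if, for $\prob$-a.e.\ $\om$ and every
  $t>0$, the law of $X^{(n)}$ under $\Prob_0^\om$ converges weakly to that of
  $\Sigma W$ in the Skorohod space $D([0,t],\bbR^d)$.
\end{definition}

\begin{theorem}\label{thm:main}
  Let $d\geq2$, let Assumption~\ref{ass:env} hold, and suppose that
  \begin{equation}\label{eq:moment}
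    \mean[\om(e)]<\infty
    \quad\text{and}\quad
    \mean[1/\om(e)]<\infty
    \qquad\text{for all } e\in E_d.
  \end{equation}
  Then $X$ satisfies the QFCLT, and $\Sigma^2$ is deterministic and nondegenerate.
\end{theorem}

\begin{remark}
  Andres, Deuschel and Slowik \cite[Theorem~1.3]{ADS15} reach this conclusion
  when $\om(e)\in L^p(\prob)$ and $1/\om(e)\in L^q(\prob)$ for some
  $p,q\in(1,\infty]$ with $1/p+1/q<2/d$. Their hypothesis implies
  \eqref{eq:moment}, so Theorem~\ref{thm:main} contains their theorem in full.
\end{remark}

Under a first moment condition, the invariance principle has been known to hold
in $\prob$-probability since \cite{KV86,DMFGW89}. The almost sure statement was
obtained in \cite{SS04} for uniformly elliptic environments. For i.i.d.\
conductances it holds without moment conditions, by a series of works that
includes \cite{BB07,MP07,BD10,ABDH13}. General ergodic environments do require
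such conditions: in the example of \cite{BBT16} the QFCLT fails although $\om(e)$
and $1/\om(e)$ have moments of all orders below one.

Biskup \cite{Bi11} proved Theorem~\ref{thm:main} for $d=2$ by a planar argument.
For $d\geq3$, Bella and Sch\"affner \cite{BS20} relaxed the condition of
\cite{ADS15} to $1/p+1/q<2/(d-1)$. Biskup, Chen, Kumagai and Wang \cite{BCKW21}
gave a different proof for $1/p+1/q<2/d$, which also allows long jumps. For
diffusions in a periodic potential, Ba and Mathieu \cite{BM15} showed that the
analogue of \eqref{eq:moment} suffices. Condition \eqref{eq:moment} is put forward
as the optimal one in \cite{ADS15} and \cite{BCKW21}. We know of no earlier proof
that it suffices for $d\geq3$; compare the recent account in \cite{To26}.

\subsection{The method}
As usual, we write $X_t=M_t+\chi(\om,X_t)$, where $\chi$ is the \emph{corrector}
and $M$ is a martingale. The invariance principle for $M$ is routine, and the
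difficulty is to show that $\chi(\om,X_t)$ is negligible. The existing proofs in
higher dimensions first show that $\chi$ is sublinear on average. They then
upgrade this, by Moser iteration in \cite{ADS15,BS20} and by heat kernel bounds
in \cite{BCKW21}. We need neither step. Instead we estimate $\chi$ directly at the
point where the walk leaves a finite set.

Let $U\ni0$ be a finite set with exit time $T_U$, and let $G$ be its Green function
with pole at $0$. For any function $f$, Dynkin's formula gives
\begin{equation*}
  \Mean_0^\om\big[|f(X_{T_U})-f(0)|\big]
  \;\leq\;
  \sum_e\om(e)\,|\nabla G(e)|\,|\nabla f(e)|.
\end{equation*}
One test function and the Cauchy--Schwarz inequality reduce the right-hand side
to the sum $\sum_x w(x)G(x)^{1+1/d}$, where $w$ is $\nu^\om$ plus the energy density of
$f$. In our application $w$ is stationary but merely integrable, so H\"older's
inequality cannot separate it from $G$. However, for every $K>\mean[w]$ there is a
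finite stationary function $h\geq0$ with
\begin{equation*}
  \cL^\om h\;\leq\;K-w .
\end{equation*}
Since $G^{1+1/d}$ is subharmonic away from the origin, summation by parts against
$h$ replaces the weight $w$ by the constant $K$, up to a single term at the
origin. The ordinary Sobolev inequality of $\bbZ^d$ then closes the estimate. We
take for $f$ the difference between $\chi$ and a bounded approximation of it.

Several of these ingredients are borrowed. The construction of $\chi$ and the
treatment of $M$ are standard \cite{MP07,Bi11,ADS15}. Approximating the corrector
and bounding the error along the path by its energy is the idea of Kipnis and
Varadhan \cite{KV86}, who used it for the stationary process. The function $h$
comes from the classical filling scheme of ergodic theory \cite{CO60,Ne79,De10}.
The test function and the way the Sobolev inequality is used belong to the theory
of elliptic equations with measure data, in the form that goes back to Boccardo
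and Gallou\"et \cite{BG89}. The final stopping argument is adapted from
\cite{FK97,ADS15}. Closest in spirit is \cite{BM15}, where the corrector is
controlled only along the path and an inconvenient reference measure is exchanged
for a better one by a time change. What appears to be new here is the pairing of
$h$ with a convex function of $G$ (Lemma~\ref{lem:weight}).

Unlike \cite{ADS15,BS20}, we do not prove that $\max_{|x|\leq n}|\chi(\om,x)|=o(n)$.
For $d\geq3$ this can be false under \eqref{eq:moment}; see \cite{BCKW21}, where
sublinearity along the path is proposed as a way around this obstacle.

Section~\ref{sec:QFCLT} proves Theorem~\ref{thm:main} from one deterministic
estimate, which is established for general weighted graphs in
Section~\ref{sec:green}. Beyond basic facts on Markov processes, we use without
proof only the pointwise ergodic theorem (in time and in space), the martingale
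central limit theorem and the Loomis--Whitney inequality.

\section{Quenched invariance principle}\label{sec:QFCLT}
Assumption~\ref{ass:env} and \eqref{eq:moment} are in force throughout this section.

\subsection{Harmonic embedding and the corrector}
The material in this subsection is well known. We include the proofs to keep the
paper self-contained.

\begin{definition}
  A \emph{cocycle} is a measurable map $\Psi\colon\Omega\times\bbZ^d\to\bbR$ such
  that, $\prob$-a.s., $\Psi(\om,y)-\Psi(\om,x)=\Psi(\tau_x\om,y-x)$ for all
  $x,y\in\bbZ^d$. Let $\Lcov$ be the space of cocycles with
  \begin{equation*}
    \|\Psi\|^2:=\mean\Big[\sum_{x\sim0}\om_{0x}\,\Psi(\om,x)^2\Big]<\infty .
  \end{equation*}
\end{definition}

A cocycle vanishes at $x=0$, and summation along paths recovers it from its values
at the neighbors of $0$. Hence a Cauchy sequence in $\Lcov$ has a subsequence that
converges a.s.\ at every $x$, and $\Lcov$ is a Hilbert space.

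For bounded measurable $\phi\colon\Omega\to\bbR$ put
$\mD\phi(\om,x):=\phi(\tau_x\om)-\phi(\om)$. Since $\mean[\mu^\om(0)]<\infty$, these
cocycles lie in $\Lcov$, and so do the coordinates $\Pi_j(\om,x):=x_j$. Let $\Lpot$
be the closure of the space of all $\mD\phi$. The corrector
$\chi=(\chi_1,\dots,\chi_d)$ is defined by letting $\chi_j$ be the orthogonal
projection of $\Pi_j$ onto $\Lpot$. We set
\begin{equation*}
  \Phi(\om,x):=x-\chi(\om,x),
  \qquad
  M_t:=\Phi(\om,X_t).
\end{equation*}

\begin{lemma}\label{lem:harm}
  For $\prob$-a.e.\ $\om$, we have $\cL^\om\Phi(\om,\cdot)=0$ on $\bbZ^d$.
\end{lemma}

\begin{proof}
  The cocycle property gives $\Phi_j(\tau_{-x}\om,x)=-\Phi_j(\om,-x)$. Since
  $\Phi_j$ is orthogonal to $\Lpot$ and $\prob$ is shift invariant, every bounded
  $\phi$ satisfies
  \begin{equation*}
    0=\mean\Big[\sum_{x\sim0}\om_{0x}\Phi_j(\om,x)\big(\phi(\tau_x\om)-\phi(\om)\big)\Big]
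     =-2\,\mean\Big[\phi(\om)\sum_{x\sim0}\om_{0x}\Phi_j(\om,x)\Big].
  \end{equation*}
  All terms are integrable by the Cauchy--Schwarz inequality. This proves the
  claim at the origin, and the cocycle property carries it to every site.
\end{proof}

\begin{lemma}\label{lem:env}
  For $\prob$-a.e.\ $\om$ the walk does not explode. Moreover, if
  $\phi\in L^1(\prob)$, then for $\prob$-a.e.\ $\om$,
  \begin{equation}\label{eq:birkhoff}
    \lim_{t\to\infty}\frac1t\int_0^t\phi(\tau_{X_s}\om)\,\md s=\mean[\phi]
    \qquad\Prob_0^\om\text{-a.s.}
  \end{equation}
\end{lemma}

\begin{proof}
  Let $p^\om(t,x,y)$ be the transition kernel of the walk killed at its explosion
  time. It is positive for $t>0$. It is symmetric, being the increasing limit of the
  kernels killed outside finite boxes, which are exponentials of symmetric
  matrices. Thus $p^{\tau_{-x}\om}(t,0,x)=p^\om(t,0,-x)$, and for $\phi\geq0$,
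  \begin{equation}\label{eq:stat}
    \mean\Big[\sum_x p^\om(t,0,x)\,\phi(\tau_x\om)\Big]
    =\mean\Big[\phi(\om)\sum_x p^\om(t,0,-x)\Big]
    \leq\mean[\phi].
  \end{equation}
  Take $\phi(\om)=\mu^\om(0)$ and integrate in time. The number of jumps before
  time $t$, averaged over the walk and the environment, is at most
  $t\,\mean[\mu^\om(0)]<\infty$. So there is no explosion, \eqref{eq:stat} is an
  equality, and $\prob$ is stationary for the Markov process
  $(\tau_{X_t}\om)_{t\geq0}$.

  Suppose that $\sum_xp^\om(t,0,x)\ind_A(\tau_x\om)=\ind_A(\om)$ a.s.\ for some
  $t>0$. By positivity of the kernel, $\ind_A\circ\tau_x=\ind_A$ a.s.\ for all $x$,
  so $\prob[A]\in\{0,1\}$. A stationary Markov process whose semigroup has only
  trivial invariant sets is ergodic \cite[Theorem~3.2.4]{DZ96}. Birkhoff's theorem
  now gives \eqref{eq:birkhoff}.
\end{proof}

\begin{prop}\label{prop:mart}
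  For $\prob$-a.e.\ $\om$, the processes $M^{(n)}_t:=n^{-1}M_{n^2t}$ converge in
  law under $\Prob_0^\om$ to a Brownian motion with the nondegenerate covariance
  matrix
  \begin{equation*}
    \Sigma^2_{ij}=\mean\Big[\sum_{x\sim0}\om_{0x}\,\Phi_i(\om,x)\,\Phi_j(\om,x)\Big].
  \end{equation*}
\end{prop}

\begin{proof}
  We use the martingale central limit theorem
  \cite[Theorem~VIII.3.22]{JS03} (see also \cite{He82}). It states that locally
  square integrable martingales $M^{(n)}$ starting at $0$ converge in law to
  $\Sigma W$ if, for all $t,\ve>0$, the following two limits hold in probability:
  $\langle M^{(n)}_i,M^{(n)}_j\rangle_t\to t\,\Sigma^2_{ij}$, and the compensator of
  $\sum_{s\leq t}|\Delta M^{(n)}_s|^2\ind_{\{|\Delta M^{(n)}_s|>\ve\}}$ tends to $0$.

  By Lemmas~\ref{lem:harm} and~\ref{lem:env}, $M$ is a locally square integrable
  martingale, localized by the exit times from boxes. By the cocycle property, the
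  two quantities in question equal $n^{-2}\int_0^{n^2t}\phi(\tau_{X_s}\om)\,\md s$
  with $\phi=a_{ij}$ and $\phi=b_{\ve n}$, respectively, where
  \begin{equation*}
    a_{ij}(\om):=\sum_{x\sim0}\om_{0x}\Phi_i(\om,x)\Phi_j(\om,x),
    \qquad
    b_r(\om):=\sum_{x\sim0}\om_{0x}|\Phi(\om,x)|^2\ind_{\{|\Phi(\om,x)|>r\}}.
  \end{equation*}
  By \eqref{eq:birkhoff}, the first converges to $t\,\Sigma^2_{ij}$. The upper limit
  of the second is at most $t\,\mean[b_r]$ for every $r\in\bbN$, and
  $\mean[b_r]\to0$ as $r\to\infty$.

  For nondegeneracy, fix a unit vector $v$ and let
  $\ell(\Psi):=\mean[\sum_{x\sim0}(v\cdot x)\Psi(\om,x)]$. The Cauchy--Schwarz
  inequality gives $\ell(\Psi)^2\leq\mean[\nu^\om(0)]\,\|\Psi\|^2$. By shift
  invariance $\ell(\mD\phi)=0$, so $\ell$ vanishes on $\Lpot$. Hence
  $\ell(v\cdot\Phi)=\ell(v\cdot\Pi)=2$, and
  $v\cdot\Sigma^2v=\|v\cdot\Phi\|^2\geq4/\mean[\nu^\om(0)]>0$.
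\end{proof}

\subsection{Sublinearity of the corrector at exit times}
Let $B(n):=[-n,n]^d\cap\bbZ^d$ and $T_U:=\inf\{t\geq0:X_t\notin U\}$. The main
step is the following statement, in which the set $U$ may depend on $\om$ in any
way.

\begin{prop}\label{prop:sublin}
  For $\prob$-a.e.\ $\om$ and $j=1,\dots,d$,
  \begin{equation*}
    \lim_{n\to\infty}\;\frac1n\,\max_{U:\;0\in U\subset B(n)}
    \Mean_0^\om\big[|\chi_j(\om,X_{T_U})|\big]=0 .
  \end{equation*}
\end{prop}

We first construct the stationary supersolution, using the filling scheme.

\begin{lemma}\label{lem:fill}
  Let $w\colon\Omega\to\bbR$ be integrable and $K>\mean[w]$. There is a measurable
  $h\colon\Omega\to[0,\infty)$ such that, for $\prob$-a.e.\ $\om$, the function
  $h^\om(x):=h(\tau_x\om)$ satisfies
  \begin{equation*}
    \cL^\om h^\om(x)\leq K-w(\tau_x\om)\qquad\text{for all }x\in\bbZ^d.
  \end{equation*}
\end{lemma}

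\begin{proof}
  Write $m(\om):=\mu^\om(0)$ and
  $Q\phi(\om):=m(\om)^{-1}\sum_{x\sim0}\om_{0x}\,\phi(\tau_x\om)$. Shift invariance
  gives $\mean[m\,Q\phi]=\mean[m\phi]$ for $\phi\geq0$. Define
  \begin{equation*}
    h_0:=0,
    \qquad
    h_{k+1}:=\Big(\frac{w-K}{m}+Qh_k\Big)^{\!+}.
  \end{equation*}
  By induction, $h_k\leq h_{k+1}$ and $\mean[mh_k]<\infty$. The limit
  $h\colon\Omega\to[0,\infty]$ satisfies
  \begin{equation}\label{eq:h}
    h\geq\frac{w-K}{m}+Qh .
  \end{equation}
  In particular, $h(\om)=\infty$ whenever $h(\tau_x\om)=\infty$ for some $x\sim0$.
  So the event $\{h=\infty\}$ is shift invariant. If it had probability one, then
  $Qh_k\uparrow\infty$ a.s., and
  \begin{align*}
    0\leq\mean\big[m(h_{k+1}-h_k)\big]
    &=\mean\big[m(h_{k+1}-Qh_k)\big]\\
    &=\mean\big[\max\{w-K,\,-m\,Qh_k\}\big]
    \;\longrightarrow\;\mean[w]-K<0
  \end{align*}
  by dominated convergence, the last integrand being at most $|w-K|$ in absolute
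  value. This is absurd, so the event is null by ergodicity, and we redefine $h$ to
  be $0$ on it. Now \eqref{eq:h} reads $m(Qh-h)\leq K-w$ a.s. This is the claim at
  $x=0$, and shifting gives it at all $x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sublin}]
  Put $K:=\mean[\nu^\om(0)]+2$ and let $\ve>0$. As $\chi_j\in\Lpot$, there is a
  bounded $\phi$ such that $\Psi:=(\chi_j-\mD\phi)/\ve$ satisfies $\|\Psi\|\leq1$.
  The function
  \begin{equation*}
    w(\om):=\nu^\om(0)+\sum_{x\sim0}\om_{0x}\,\Psi(\om,x)^2
  \end{equation*}
  has $\mean[w]<K$. Let $h$ be given by Lemma~\ref{lem:fill}. The spatial ergodic
  theorem \cite[Chapter~6]{Kr85} states that the average of $w(\tau_x\om)$ over
  $x\in B(n)$ tends to $\mean[w]$ a.s. So for a.e.\ $\om$ and all large $n$, with
  $R:=3n$,
  \begin{equation*}
    |B(n)|\leq R^d,
    \qquad
    \sum_{x\in B(n)}w(\tau_x\om)\leq KR^d,
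    \qquad
    h^\om(0)\leq R.
  \end{equation*}
  By the cocycle property, $x\mapsto w(\tau_x\om)$ is the weight \eqref{eq:w}
  associated with $f=\Psi(\om,\cdot)$. Thus Theorem~\ref{thm:exit} below applies to
  every $U$ with $0\in U\subset B(n)$. It gives
  $\Mean_0^\om[|\Psi(\om,X_{T_U})|]\leq3C_1n$, where $C_1$ depends only on $d$ and
  $K$. Therefore
  \begin{equation*}
    \Mean_0^\om\big[|\chi_j(\om,X_{T_U})|\big]\leq2\sup|\phi|+3C_1\ve n .
  \end{equation*}
  Divide by $n$, let $n\to\infty$, and then let $\ve\to0$ along a sequence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
It remains to choose $U$ so that the walk is stopped as soon as the corrector
becomes large.

\begin{prop}\label{prop:path}
  For $\prob$-a.e.\ $\om$ and all $t,\delta>0$,
  \begin{equation*}
    \lim_{n\to\infty}
    \Prob_0^\om\Big[\sup_{s\leq n^2t}|\chi(\om,X_s)|>\delta n\Big]=0 .
  \end{equation*}
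\end{prop}

\begin{proof}
  Fix $\om$ for which Propositions~\ref{prop:mart} and~\ref{prop:sublin} hold. We
  may assume $\delta\leq1$. For an integer $L\geq2$ let
  \begin{equation*}
    U:=\{x\in B(Ln):|\chi(\om,x)|\leq\delta n\},
  \end{equation*}
  which contains $0$. On the event in question, $T_U\leq n^2t$. If
  $|\chi(\om,X_{T_U})|\leq\delta n$, then $X_{T_U}\notin B(Ln)$, and so
  $|M_{T_U}|\geq(L-1)n$. By Markov's inequality, the probability of the event is
  therefore at most
  \begin{equation*}
    \frac{1}{\delta n}\,\Mean_0^\om\big[|\chi(\om,X_{T_U})|\big]
    +\Prob_0^\om\Big[\sup_{s\leq t}|M^{(n)}_s|\geq L-1\Big].
  \end{equation*}
  As $n\to\infty$, the first term vanishes by Proposition~\ref{prop:sublin}. By
  Proposition~\ref{prop:mart}, the upper limit of the second is at most the
  probability that $\sup_{s\leq t}|\Sigma W_s|\geq L-1$. Now let $L\to\infty$.
\end{proof}

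Thus, for a.e.\ $\om$, the difference $X^{(n)}-M^{(n)}$ tends to zero in
$\Prob_0^\om$-probability, uniformly on bounded time intervals. Together with
Proposition~\ref{prop:mart}, this proves Theorem~\ref{thm:main}. \qed

\section{A Green function estimate on general weighted graphs}\label{sec:green}
This section is deterministic and independent of the previous one. Let $(V,E)$ be
an infinite, connected, locally finite graph with conductances
$\om\in(0,\infty)^E$. The objects $\nu^\om$, $\cL^\om$, $X$ and $T_U$ are defined as
on the lattice. Orient the edges arbitrarily, and put $\nabla u(e):=u(y)-u(x)$ if
$e$ leads from $x$ to $y$. If $u$ has finite support and $v$ is any function on
$V$, summation by parts gives
\begin{equation}\label{eq:parts}
  \cE^\om(u,v):=\sum_{e\in E}\om(e)\,\nabla u(e)\,\nabla v(e)
  =-\sum_{V}u\,\cL^\om v=-\sum_{V}v\,\cL^\om u ,
\end{equation}
all sums being finite. The only geometric input is an unweighted Sobolev
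inequality.

\begin{assumption}\label{ass:graph}
  There are $d\geq2$ and $\CS<\infty$ such that every finitely supported
  $u\colon V\to\bbR$ satisfies
  \begin{equation}\label{eq:sob}
    \Big(\sum_{V}|u|^{d/(d-1)}\Big)^{(d-1)/d}\leq\CS\sum_{e\in E}|\nabla u(e)| .
  \end{equation}
\end{assumption}

\begin{remark}
  On $\bbZ^d$ this is classical and holds with $\CS=1$. Indeed, let $\hat x_i$ be
  $x$ with its $i$th coordinate deleted, and let $a_i(\hat x_i)$ be the sum of
  $|\nabla u|$ over the line through $x$ in direction $i$. Then
  $|u(x)|^d\leq\prod_ia_i(\hat x_i)$, and \eqref{eq:sob} follows from the
  Loomis--Whitney inequality
  $\sum_x\prod_ia_i(\hat x_i)^{1/(d-1)}\leq\prod_i\big(\sum a_i\big)^{1/(d-1)}$;
  see \cite[Lemma~9.4]{Br11}.
\end{remark}

\subsection{The Green function}
Let $U\subset V$ be finite and $x_0\in U$. The function
\begin{equation*}
  G(x):=\Mean_{x_0}^\om\Big[\int_0^{T_U}\ind_{\{X_t=x\}}\,\md t\Big]
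\end{equation*}
is finite and nonnegative, and it vanishes outside $U$. By Dynkin's formula and
\eqref{eq:parts}, every $v\colon V\to\bbR$ satisfies
\begin{equation}\label{eq:dynkin}
  \Mean_{x_0}^\om\big[v(X_{T_U})\big]-v(x_0)=\sum_VG\,\cL^\om v=-\cE^\om(G,v).
\end{equation}
In particular, $\cE^\om(G,v)=v(x_0)$ if $v$ vanishes outside $U$. Equivalently,
$-\cL^\om G=\ind_{\{x_0\}}$ on $U$.

\subsection{An inequality for exit distributions}
With a function $f\colon V\to\bbR$ we associate the weight
\begin{equation}\label{eq:w}
  w(x):=\nu^\om(x)+\sum_{y\sim x}\om_{xy}\big(f(y)-f(x)\big)^2 .
\end{equation}

\begin{theorem}\label{thm:exit}
  Let Assumption~\ref{ass:graph} hold, let $K,R\geq1$, and let $U$, $x_0$, $f$ and
  $w$ be as above. Suppose that
  \begin{equation}\label{eq:size}
    |U|\leq R^d
    \qquad\text{and}\qquad
    \sum_Uw\leq KR^d,
  \end{equation}
  and that there is a function $h\colon V\to[0,\infty)$ with
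  \begin{equation}\label{eq:super}
    h(x_0)\leq R
    \qquad\text{and}\qquad
    \cL^\om h\leq K-w\quad\text{on }U.
  \end{equation}
  Then, with a constant $C_1$ depending only on $d$, $\CS$ and $K$,
  \begin{equation*}
    \Mean_{x_0}^\om\big[|f(X_{T_U})-f(x_0)|\big]\leq C_1R .
  \end{equation*}
\end{theorem}

For the proof we set
\begin{equation*}
  g:=R^{d-2}G,
  \qquad
  \al:=1+\frac1d,
  \qquad
  S:=1+R^{-d}\sum_Ug^\al .
\end{equation*}
The first step removes the weight.

\begin{lemma}\label{lem:weight}
  Under the hypotheses of Theorem~\ref{thm:exit},
  \begin{equation*}
    \sum_Uw\,(1+g^\al)\leq(K+2)\,R^dS .
  \end{equation*}
\end{lemma}

\begin{proof}
  Convexity gives $g(y)^\al-g(x)^\al\geq\al\,g(x)^{1/d}(g(y)-g(x))$, so on all of $V$,
  \begin{equation*}
    -\cL^\om(g^\al)\leq-\al\,g^{1/d}\,\cL^\om g
    =\al\,R^{d-2}g(x_0)^{1/d}\,\ind_{\{x_0\}} .
  \end{equation*}
  The equality holds outside $U$ because $g=0$ there. From $g(x_0)^\al\leq R^dS$ and
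  $R,S\geq1$ we get $g(x_0)^{1/d}\leq(R^dS)^{1/(d+1)}\leq RS$. Using
  \eqref{eq:super}, \eqref{eq:parts} and $h\geq0$, we obtain
  \begin{equation*}
    \sum_U(w-K)\,g^\al
    \leq-\sum_Vg^\al\,\cL^\om h
    =-\sum_Vh\,\cL^\om(g^\al)
    \leq\al\,h(x_0)R^{d-1}S
    \leq2R^dS .
  \end{equation*}
  Add to this the inequality $\sum_Uw+K\sum_Ug^\al\leq KR^dS$, which follows from
  \eqref{eq:size}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exit}]
  Let $F(e):=\max\{1/\om(e),\,|\nabla f(e)|\}$, so that
  $\sum_{e\ni x}\om(e)F(e)^2\leq w(x)$ for all $x$. Set
  \begin{equation*}
    J:=R^{1-d}\sum_{e\in E}\om(e)\,F(e)\,|\nabla g(e)|\;<\;\infty .
  \end{equation*}
  The function $v=|f-f(x_0)|$ satisfies $|\nabla v|\leq F$, so \eqref{eq:dynkin}
  gives $\Mean_{x_0}^\om[|f(X_{T_U})-f(x_0)|]\leq RJ$. We bound $J$ by comparing it
  with $S$ in both directions.

  First, the function $v=1-(1+g)^{-1/d}$ vanishes outside $U$ and is at most $1$,
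  so $\cE^\om(g,v)=R^{d-2}v(x_0)\leq R^{d-2}$. Let $\bar g(e)$ be the larger of the
  values of $g$ at the endpoints of $e$. By the mean value theorem,
  $\nabla g\,\nabla v\geq d^{-1}(1+\bar g)^{-\al}(\nabla g)^2$ on every edge. Hence
  \begin{equation*}
    \sum_{e\in E}\om(e)\,\frac{(\nabla g(e))^2}{(1+\bar g(e))^\al}\leq d\,R^{d-2}.
  \end{equation*}
  Only edges meeting $U$ contribute to $J$, and on such an edge $\bar g(e)$ is
  attained at an endpoint in $U$. The Cauchy--Schwarz inequality, the bound
  $(1+g)^\al\leq2(1+g^\al)$ and Lemma~\ref{lem:weight} therefore yield
  \begin{equation}\label{eq:JS}
    J^2
    \leq d\,R^{-d}\sum_{e\cap U\neq\emptyset}\om(e)F(e)^2\,(1+\bar g(e))^\al
    \leq d\,R^{-d}\sum_Uw\,(1+g)^\al
    \leq2d(K+2)\,S .
  \end{equation}

  Second, $\al<d/(d-1)$ and $|U|\leq R^d$. H\"older's inequality, \eqref{eq:sob} and
  $\om F\geq1$ give
  \begin{equation}\label{eq:SJ}
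    (S-1)^{1/\al}
    \leq\Big(R^{-d}\sum_Ug^{d/(d-1)}\Big)^{(d-1)/d}
    \leq\CS R^{1-d}\sum_{e\in E}|\nabla g(e)|
    \leq\CS J .
  \end{equation}

  Combining \eqref{eq:JS} and \eqref{eq:SJ}, we find
  $J^2\leq2d(K+2)\big(1+(\CS J)^\al\big)$. Since $\al<2$, this bounds $J$ by a
  constant depending only on $d$, $\CS$ and $K$.
\end{proof}

\end{document}
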